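\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\si{\sigma}
\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\def\SS{\mathcal S}
\def\KK{\mathcal K}
\def\PP{\mathcal P}
\def\fine{{\hfill\qedsymbol}}
\numberwithin{equation}{section}

\begin{document}

\title[]{The Riemann Hypothesis does not imply an Euler product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We show that every functional equation of Riemann type with degree $d>4$ and large enough conductor is satisfied by an entire Dirichlet series which obeys the Ramanujan condition and the Riemann Hypothesis, but has no Euler product. Apart from the normalization $a(1)=1$, any finite number of its coefficients may be prescribed. Its non-trivial zeros are simple and asymptotically equally spaced.

\vskip.5cm
\section{Introduction}

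Let
\[
F(s)=\sum_{n=1}^\infty\frac{a(n)}{n^s},\qquad s=\si+it,
\]
belong to the {\it extended Selberg class} $\SS^\sharp$. This means that $F\not\equiv0$, the series converges absolutely for $\si>1$, $(s-1)^mF(s)$ is entire of finite order for some $m$, and
\begin{equation}
\label{FE}
\Lambda(s)=\omega\,\overline{\Lambda(1-\overline s)},\qquad \Lambda(s)=\gamma(s)F(s),\qquad \gamma(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j),
\end{equation}
where $Q>0$, $\lambda_j>0$, $\Re\mu_j\geq0$ and $|\omega|=1$. The {\it degree} is $d=2\sum_j\lambda_j$. Adding the Ramanujan condition $a(n)\ll n^\eps$ and an Euler product gives the {\it Selberg class} $\SS$; see Selberg \cite{Sel} and Kaczorowski-Perelli \cite{KP1}. We say that $F(s)$ satisfies the {\it Riemann Hypothesis} if it does not vanish for $\si>1/2$.

\medskip
Since the work of Davenport-Heilbronn \cite{DH}, the Euler product has been regarded as indispensable for the Riemann Hypothesis. To turn this principle into a precise statement one has to allow for Dirichlet polynomial factors such as $1+6^{1/2-s}$. Assuming $a(1)=1$, we say that $F(s)$ has a {\it partial Euler product} if there is a finite set of primes $\PP$ such that
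\begin{equation}
\label{PEP}
a(mn)=a(m)a(n)\quad\text{whenever $(m,n)=1$ and $n$ has no prime factor in $\PP$.}
\end{equation}
This covers the product of an Euler product and a Dirichlet polynomial. The converse problem for the Riemann Hypothesis is then the following: {\it must a function in $\SS^\sharp$ which satisfies the Riemann Hypothesis have a partial Euler product?}

\medskip
The known results point to a positive answer. Kaczorowski-Kulas \cite{KK} settled the case $d=1$, and there are no functions with $0<d<1$ or $1<d<2$, see \cite{KP1} and \cite{KP7}. In several other families the lack of an Euler product even forces zeros in $\si>1$. This was shown by Conrey-Ghosh \cite{CG} for a cusp form of weight $24$, by Saias-Weingartner \cite{SW} for series with periodic coefficients, by Booker-Thorne \cite{BT} for cusp forms on $\Gamma_1(N)$, and by Righetti \cite{Rig} for combinations of suitably orthogonal Euler products. On the other hand, there are many constructions of functions with a symmetry $s\mapsto1-\overline s$ and zeros on a line, see e.g. Lagarias-Suzuki \cite{LS} and Furmaniak \cite{Fur}, but they do not produce members of $\SS^\sharp$. In fact, we know of no published example of a function of positive degree in $\SS^\sharp$ for which the Riemann Hypothesis has been proved.

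\medskip
We show that the answer is negative in every degree $d>4$, even under the Ramanujan condition.

\medskip
{\bf Theorem 1.} {\sl Fix $\lambda_j$ and $\mu_j$ as above with $d>4$, and let $a_2,\dots,a_J\in\CC$. There exists $Q_0$ such that for every $Q\geq Q_0$ and every $|\omega|=1$ there is an entire $F\in\SS^\sharp$ satisfying \eqref{FE} with the following properties.

{\rm (i)} $a(1)=1$, $a(n)=a_n$ for $2\leq n\leq J$, and $a(n)\ll n^{-c}$ with some $c=c(d)>0$.

{\rm (ii)} All zeros of $\Lambda(s)$ are simple and lie on the line $\si=1/2$.

{\rm (iii)} $F(s)$ has no partial Euler product.}

\medskip
Thus {\it the Riemann Hypothesis and the other axioms of $\SS$ do not imply the Euler product axiom}. If the conductor is left free, they imply no relation at all among finitely many of the coefficients $a(2),a(3),\dots$. The theorem applies to classical $\gamma$-factors, for instance $(q/\pi^5)^{s/2}\Gamma(s/2)^5$ with any large integer $q$, but $d$ need not be an integer. The proof gives the same $Q_0$ for all $(a_2,\dots,a_J)$ in a bounded set, so a single functional equation has a continuum of such solutions.

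\medskip
The functions we construct behave quite differently from the classical $L$-functions.

\medskip
{\bf Theorem 2.} {\sl The function $F(s)$ in Theorem $1$ can be chosen so that $F(s)$ and $1/F(s)$ are bounded for $\si\geq1/2+\delta$, for every $\delta>0$, and so that the positive ordinates $t_1<t_2<\dots$ of the zeros of $\Lambda(s)$ satisfy}
\[
t_{k+1}-t_k\sim\frac{2\pi}{d\log t_k}\qquad(k\to\infty).
\]

\medskip
Hence, in the absence of an Euler product, the Riemann Hypothesis yields neither large values to the right of the critical line nor any asymptotic deviation of the gaps between zeros from their average.

\medskip
We briefly describe the proof. We prescribe the zeros, and hence the sawtooth function which $\arg F(1/2+it)$ has to follow. Its high frequencies are then turned into a Dirichlet series by sampling at products of three integers. This changes the argument by a smooth error, which is absorbed by moving the zeros, and a fixed point theorem closes the loop. The product structure makes the sampling error small at all heights simultaneously.

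Several ingredients have precedents. To a first approximation $F(s)$ is a non-vanishing function plus its reflection under \eqref{FE}, as in Gonek's model \cite{Gon} for $\zeta(s)$. The separation of low and high frequencies resembles the hybrid product of Gonek-Hughes-Keating \cite{GHK}. Continuous models with prescribed zeros were discretized, without a functional equation, by Diamond-Montgomery-Vorhauer \cite{DMV} and Seip \cite{Sei}. Finally, estimating a product of three Dirichlet polynomials by two mean values and one pointwise bound is standard in the theory of primes in short intervals.

\medskip
Our examples are not explicit, and their abscissa of absolute convergence is smaller than $1$. The condition $d>4$ is needed in Lemma 2 below, and we leave open the following

\medskip
{\bf Question.} Does the Riemann Hypothesis imply a partial Euler product for the functions in $\SS^\sharp$ with $2\leq d\leq4$\,? \fine

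\section{The sampling polynomials}

We fix $0<\eta\leq1/4$ so small that
\begin{equation}
\label{B}
B=\frac{(2+\eta)(1+\eta)}{1-\eta}\quad\text{satisfies}\quad 2B<d.
\end{equation}
Let $\alpha\geq0$ be a non-zero smooth function with compact support in $(1,1+\eta)$, and put $\alpha_\eta(y)=\eta^{-1}\alpha(y/\eta)$. The convolution $\varphi=\alpha*\alpha*\alpha_\eta$ is supported in $[2+\eta,(2+\eta)(1+\eta)]$, and we normalize $\alpha$ by
\[
\int_0^\infty\varphi(y)\frac{\dd y}{y}=1.
\]
Writing $\tilde f(w)=\int_0^\infty f(y)e^{-yw}\dd y$ we have $\tilde\varphi(w)=\tilde\alpha(w)^2\tilde\alpha(\eta w)$, and partial integration gives
\begin{equation}
\label{decay}
\tilde\varphi(w),\ \tilde\varphi'(w)\ll e^{-2\Re w}(1+|w|)^{-2}\qquad(\Re w\geq0).
\end{equation}
Unless otherwise stated, implied constants depend only on the $\lambda_j$, the $\mu_j$, $\eta$ and $\alpha$.

For large real $L$ we define
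\[
A_L(w)=\frac1L\sum_{n=1}^\infty\alpha\Big(\frac{\log n}{L}\Big)n^{-1-w},\qquad \Omega_L(w)=L\,A_L(w)^2A_{\eta L}(w),
\]
\[
\Delta_L(w)=\Omega_L(w)-L\tilde\varphi(Lw).
\]
Thus $\Omega_L(w)$ is a Dirichlet polynomial supported on integers with at least three prime factors, counted with multiplicity.

We need two classical estimates. The mean value theorem of Montgomery-Vaughan \cite{MV} gives
\begin{equation}
\label{MV}
\int_I\Big|\sum_nc_nn^{-iv}\Big|^2\dd v\ll\sum_n(|I|+n)|c_n|^2
\end{equation}
for every interval $I$. Vinogradov's bound, see Chapter 8 of Iwaniec-Kowalski \cite{IK}, states that with an absolute $\beta>0$
\begin{equation}
\label{Vin}
\sum_{n\leq X}n^{-iv}\ll X\exp\Big(-\beta\frac{\log^3X}{\log^2|v|}\Big)\qquad(2\leq X\leq|v|).
\end{equation}

\medskip
{\bf Lemma 1.} {\sl Let $L$ be large and let $I$ be an interval of length at most $e^L$.

{\rm (a)} For $x\geq0$, uniformly in the position of $I$,
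\[
\int_I|\Omega_L(x+iv)|\dd v\ll e^{-2Lx},\qquad\int_I\big(|\Omega_L'(iv)|+|\Delta_L'(iv)|\big)\dd v\ll L.
\]

{\rm (b)} $\Delta_L(w)\ll e^{-2L}$ for $|\Re w|\leq1$ and $|\Im w|\leq2e^{(1-\eta)L}$.

{\rm (c)} For every $0<\delta<1$ there is $c_\delta>0$ such that, if $I\subset[-2e^{L/\delta},2e^{L/\delta}]$, then}
\[
\int_I|\Delta_L'(iv)|\dd v\ll_\delta e^{-c_\delta L}.
\]

\medskip
{\it Proof.} The integers occurring in $A_L$ satisfy $|I|\leq e^L\leq n\leq e^{2L}$. Hence \eqref{MV} gives
\begin{equation}
\label{mean}
\int_I|A_L(x+iv)|^2\dd v\ll L^{-1}e^{-2Lx},\qquad\int_I|A_L'(iv)|^2\dd v\ll L.
\end{equation}
Trivially $A_{\eta L}(w)\ll1$ and $A_{\eta L}'(w)\ll L$ for $\Re w\geq0$. Now (a) follows from the Cauchy-Schwarz inequality and \eqref{decay}.

If $f$ is smooth with compact support, Poisson summation shows that $\sum_nf(n)-\int f\ll_k\int|f^{(k)}|$ for every $k\geq2$. Taking $f(u)=\alpha(L^{-1}\log u)u^{-1-w}$ we obtain
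\begin{equation}
\label{poisson}
A_L(w)-\tilde\alpha(Lw)\ll_k(1+|w|)^ke^{-(k-1)L}\qquad(|\Re w|\leq1).
\end{equation}
Let $w$ be as in (b), and call a quantity negligible if it is $O_C(e^{-CL})$ for every $C$. All of $A_L(w)$, $A_{\eta L}(w)$, $\tilde\alpha(Lw)$ and $\tilde\alpha(\eta Lw)$ are $O(e^{2L})$, and $A_L(w)-\tilde\alpha(Lw)$ is negligible by \eqref{poisson}. If $|w|\leq e^{\eta L/2}$, then $A_{\eta L}(w)-\tilde\alpha(\eta Lw)$ is negligible as well, by \eqref{poisson} with $\eta L$ in place of $L$. If $|w|>e^{\eta L/2}$, then $\tilde\alpha(Lw)\ll_ke^{2L}|w|^{-k}$ is negligible, and hence so is $A_L(w)$. In both cases $\Delta_L(w)$ is negligible, which proves (b).

In (c), the range $|v|\leq e^{(1-\eta)L}$ contributes $O(e^{-L})$ by (b) and Cauchy's estimate. Let $e^{(1-\eta)L}<|v|\leq2e^{L/\delta}$. The integers in $A_{\eta L}$ satisfy $e^{\eta L}\leq n\leq e^{\eta(1+\eta)L}\leq|v|$, so \eqref{Vin} and partial summation give
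\[
A_{\eta L}(iv),\ A_{\eta L}'(iv)\ll Le^{-c'L}
\]
with some $c'=c'(\delta)>0$. By \eqref{mean}, the integral of $|\Omega_L'(iv)|$ over this part of $I$ is $O(L^2e^{-c'L})$. The integral of $L^2|\tilde\varphi'(iLv)|$ over the same range is $O(e^{-(1-\eta)L})$ by \eqref{decay}, and (c) follows. \fine

\section{Low frequencies of a sawtooth function}

From now on $Q$ is large. We fix a square root of $\omega$, let $\theta(t)$ be a continuous argument of $\omega^{-1/2}\gamma(1/2+it)$, and put
\[
\ell(t)=\frac2d\log Q+\log(|t|+2),\qquad Y(t)=\frac{\ell(t)}{1-\eta}.
\]
Then $|\ell(t)-\ell(\tau)|\leq|t-\tau|/2$, and by Stirling's formula
\begin{equation}
\label{theta}
\theta'(t)=\frac d2\ell(t)+O(1)
\end{equation}
uniformly in $t$, $Q$ and $\omega$. Let
\[
\chi(y)=\int_{|y|}^\infty\varphi(u)\frac{\dd u}{u},\qquad\kappa(v)=\frac1\pi\int_0^\infty\chi(y)\cos(vy)\dd y.
\]
The function $\chi$ is smooth, equals $1$ near $0$ and vanishes for $|y|\geq(2+\eta)(1+\eta)$. Hence $\kappa$ is an even Schwartz function. For real $V\in L^\infty(\RR)$ we define the smooth function
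\[
KV(t)=\int_\RR V(\tau)\,Y(\tau)\,\kappa\big(Y(\tau)(t-\tau)\big)\dd\tau.
\]
Roughly, $K$ retains the frequencies of $V$ near $t$ up to $B\ell(t)$. Finally, let
\[
\psi(u)=\lfloor u+1/2\rfloor-u,
\]
which is bounded by $1/2$ and jumps by $+1$ at the points of $\ZZ+1/2$.

The next lemma says that a perturbation of $\theta$ lying in the range of $K$ affects $K\psi(\theta/\pi)$ only to second order. In its statement $Q$ and $\omega$, and hence $\ell$, $\theta$ and $K$, may depend on $\nu$.

\medskip
{\bf Lemma 2.} {\sl There is a constant $C_0$ with the following property. Let $0\leq\eps_1,\eps_2\leq1/8$, and let $\tau_\nu$ be real numbers with $\ell_\nu=\ell(\tau_\nu)\to\infty$. Let $g_\nu=KV_\nu$ with $\|V_\nu\|_\infty\leq1/2$, and let $h_\nu$ be real and locally Lipschitz. Suppose that
\[
|g_\nu'|\leq(\eps_1+o(1))\ell_\nu,\qquad|h_\nu'|\leq(\eps_2+o(1))\ell_\nu
\]
almost everywhere on $[\tau_\nu-1,\tau_\nu+1]$. Then $S_\nu=\psi(\theta/\pi-g_\nu+h_\nu)$ satisfies}
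\[
\limsup_{\nu\to\infty}\frac{|(KS_\nu)'(\tau_\nu)|}{\ell_\nu}\leq C_0(\eps_1^2+\eps_2).
\]

\medskip
{\it Proof.} We may pass to subsequences freely. Write $f^\flat(\xi)=f(\tau_\nu+\xi/\ell_\nu)$, and put $\kappa_0(\xi)=(1-\eta)^{-1}\kappa(\xi/(1-\eta))$. The Fourier transform $\int\kappa_0(\xi)e^{-iy\xi}\dd\xi$ is supported in $[-B,B]$.

We first claim that if the $W_\nu$ are uniformly bounded and $W_\nu^\flat\to W$ in the weak-$*$ topology of $L^\infty(\RR)$, then
\begin{equation}
\label{limit}
(KW_\nu)^\flat\to\kappa_0*W\qquad\text{and}\qquad\big((KW_\nu)^\flat\big)'\to\kappa_0'*W
\end{equation}
pointwise. Indeed, for $j=0,1$ we have $Y^{j+1}\kappa^{(j)}(Yv)\ll Y^{-1}|v|^{-j-2}$, and $Y(\tau)\geq\ell_\nu/2$ for $|\tau-\tau_\nu|\leq\ell_\nu$. Hence the range $|\tau-\tau_\nu|>1$ in the definition of $K$ contributes $O(1/\ell_\nu)$. On the remaining range $Y(\tau)/\ell_\nu\to1/(1-\eta)$ uniformly, so the rescaled kernels converge in $L^1(\RR)$. This proves \eqref{limit}.

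We may assume that $V_\nu^\flat\to V$ weak-$*$. Then $g_\nu^\flat\to\kappa_0*V$, locally uniformly by the bound on $g_\nu'$. We may also assume that $h_\nu^\flat-h_\nu^\flat(0)$ converges locally uniformly. By \eqref{theta}, after subtracting suitable integers and passing to a further subsequence, $(\theta/\pi-g_\nu+h_\nu)^\flat$ converges locally uniformly to a function
\[
N(\xi)=N(0)+\frac{d}{2\pi}\big(\xi+m_1(\xi)+m_2(\xi)\big).
\]
Here $m_1(0)=m_2(0)=0$, the function $m_j$ has Lipschitz constant at most $2\eps_j$, and $m_1$ differs from $-(2\pi/d)\kappa_0*V$ by a constant. In particular $N$ is strictly increasing, so $S_\nu^\flat\to\psi(N)$ almost everywhere. By \eqref{limit} and partial integration,
\begin{equation}
\label{disc}
\frac{(KS_\nu)'(\tau_\nu)}{\ell_\nu}\longrightarrow-\int_\RR\kappa_0'\,\psi(N)\dd\xi=\sum_{k\in\ZZ}\kappa_0(\xi_k)-\int_\RR\kappa_0N'\dd\xi,
\end{equation}
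where $N(\xi_k)=k+1/2$.

The points $y_k=\xi_k+m_1(\xi_k)+m_2(\xi_k)$ form an arithmetic progression with difference $2\pi/d$. Since $|y_k-\xi_k|\leq2(\eps_1+\eps_2)|\xi_k|\leq|\xi_k|/2$, we have
\[
\xi_k=y_k-m_1(y_k)+O\big((\eps_1^2+\eps_2)|y_k|\big).
\]
Hence Taylor's formula and the rapid decay of $\kappa_0'$ and $\kappa_0''$ give
\[
\kappa_0(\xi_k)=f(y_k)+O\Big(\frac{\eps_1^2+\eps_2}{1+y_k^2}\Big),\qquad f=\kappa_0-\kappa_0'm_1.
\]
Now $f$ is a Schwartz function whose Fourier transform is supported in $[-2B,2B]$, and this interval lies inside $(-d,d)$ by \eqref{B}. Therefore Poisson summation leaves only the main term:
\[
\sum_{k\in\ZZ}f(y_k)=\frac d{2\pi}\int_\RR f\dd\xi=\frac d{2\pi}\int_\RR\kappa_0(1+m_1')\dd\xi=\int_\RR\kappa_0N'\dd\xi+O(\eps_2).
\]
Thus the right hand side of \eqref{disc} is $O(\eps_1^2+\eps_2)$. \fine

\section{Proof of Theorem 1}

Throughout we write $z=s-1/2=x+it$. Let $P(s)$ be the Dirichlet polynomial obtained by keeping the terms with $n\leq J$ in the formal logarithm of $1+\sum_{n=2}^Ja_nn^{-s}$. Then
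\begin{equation}
\label{seed}
e^{P(s)}=\sum_{n=1}^\infty\frac{a^*(n)}{n^s},\qquad a^*(1)=1,\quad a^*(n)=a_n\ \ (2\leq n\leq J).
\end{equation}
This series converges absolutely for every $s$, and $a^*(n)=0$ if $n$ has a prime factor larger than $J$.

Fix $0<\eps\leq1/8$ with $2C_0\eps<1$. With a constant $C_1$ to be chosen later, let $\KK$ be the set of pairs $(g,h)$ of real functions on $\RR$ such that
\[
g=KV\ \text{ for some }\|V\|_\infty\leq1/2,\qquad|g'|\leq\eps\ell,
\]
\[
h\text{ is locally Lipschitz},\qquad|h(0)|\leq C_1,\qquad|h'|\leq\eps^2\ell\ \text{ almost everywhere}.
\]
This set is non-empty and convex. It is compact for locally uniform convergence, by the Arzel\`a-Ascoli theorem and the weak-$*$ compactness of balls in $L^\infty(\RR)$. To $(g,h)\in\KK$ we attach
\[
N(t)=\frac{\theta(t)}\pi-g(t)+h(t),\qquad S(t)=\psi(N(t)).
\]
By \eqref{theta} we have $N'\geq\ell/3$ almost everywhere, so $N$ is an increasing homeomorphism of $\RR$. We shall associate a Dirichlet series with every pair in $\KK$, and then select a pair for which \eqref{FE} holds. All estimates are uniform on $\KK$.

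\medskip
{\it The Dirichlet series.} For $j\geq0$ put $L_j=2^jY(0)$, and note that $L_0\to\infty$ as $Q\to\infty$. For $L\geq L_0$ consider the interval
\[
I_L=\{\tau:Y(\tau)\leq L\}\subset[-e^{(1-\eta)L},e^{(1-\eta)L}],
\]
and define the Dirichlet polynomials
\[
D_j(z)=\int_{L_j}^{L_{j+1}}\int_{I_L}S(\tau)\,\Omega_L(z-i\tau)\dd\tau\,\frac{\dd L}L.
\]
By Lemma 1(a) there is a constant $C_2$ such that
\begin{equation}
\label{Dj}
|D_j(z)|\leq C_2e^{-2L_jx}\quad(x\geq0),\qquad|D_j'(it)|\leq C_2L_j.
\end{equation}

To keep the coefficients small, we exponentiate these polynomials only approximately. Let $T_k(w)=\sum_{m=0}^kw^m/m!$. For all large $k$ we may write
\begin{equation}
\label{Tk}
T_k(w)=e^{w+e_k(w)},\qquad e_k(0)=0,\quad|e_k'(w)|\leq4^{-k}\qquad(|w|\leq C_2),
\end{equation}
with $e_k$ holomorphic in a neighbourhood of this disc. Put $k_j=k_0+j$, where $k_0$ is a large integer to be chosen in terms of $\eps$, and for $\si>1/2$ define
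\begin{equation}
\label{F}
F(s)=e^{P(s)}\prod_{j=0}^\infty T_{k_j}(iD_j(z))=\exp\big(P(s)+iD(z)+E(z)\big),
\end{equation}
where
\[
D(z)=\sum_{j=0}^\infty D_j(z),\qquad E(z)=\sum_{j=0}^\infty e_{k_j}(iD_j(z)).
\]
By \eqref{Dj} and \eqref{Tk}, $F(s)$ is holomorphic and non-vanishing for $\si>1/2$, and
\begin{equation}
\label{logF}
|D(z)|+|E(z)|\ll\sum_{j=0}^\infty e^{-2L_jx}\ll\log(2+1/x)\qquad(x>0).
\end{equation}
Moreover, $E(z)$ is continuous and $O(1)$ for $x\geq0$, and
\begin{equation}
\label{E}
\frac{\dd}{\dd t}E(it)\ll\sum_{j=0}^\infty4^{-k_j}L_j\ll4^{-k_0}\ell(0).
\end{equation}

We next estimate the coefficients. Write $D_j(z)=\sum_nb_j(n)n^{-s}$. For a given $L$, the coefficient of $n^{-s}$ in the integral over $I_L$ is
\[
\frac{n^{-1/2}}{\eta L^2}\int_{I_L}S(\tau)n^{i\tau}\dd\tau\sum_{n_1n_2n_3=n}\alpha\Big(\frac{\log n_1}L\Big)\alpha\Big(\frac{\log n_2}L\Big)\alpha\Big(\frac{\log n_3}{\eta L}\Big).
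\]
It vanishes unless $n\geq e^{2L}$, in which case $|I_L|\leq2n^{(1-\eta)/2}$. Denoting by $d_k(n)$ the $k$-fold divisor function, we get $b_j(n)\ll d_3(n)n^{-\eta/2}$, and $b_j(n)=0$ for $n<e^{2L_j}$. Thus $|b_j(n)|\leq n^{-\eta/4}$ if $Q$ is large, and in particular $\sum_{j,n}|b_j(n)|/n<\infty$. Hence for $\si>1$ the infinite product in \eqref{F} expands as an absolutely convergent series $\sum_nb(n)n^{-s}$ with $b(1)=1$. For $n\geq3$ we have
\[
|b(n)|\leq n^{-\eta/4}d_k(n),\qquad k=1+\sum_{2L_j\leq\log n}k_j\ll_{k_0}(\log\log n)^2.
\]
Let $\rho>0$. We use $d_k(p^m)\leq k^m\leq p^{m\rho}$ for $p>k^{1/\rho}$, and $d_k(p^m)\leq(m+1)^k$ for the other primes. This gives
\[
d_k(n)\leq n^\rho(3\log n)^{k^{1+1/\rho}}\ll_{\rho,k_0}n^{2\rho},
\]
so that $b(n)\ll_{k_0}n^{-\eta/5}$.

The coefficients of $F(s)$ are $a(n)=\sum_{m\mid n}a^*(m)b(n/m)$. Since $\sum_m|a^*(m)|m^{\eta/5}<\infty$, the sequence $a(n)n^{\eta/5}$ is bounded. Further, $b(n)=0$ for $1<n<e^{2L_0}$, so $a(n)=a^*(n)$ for $n\leq J$ if $Q$ is large. By \eqref{seed}, property (i) holds for every pair in $\KK$. Finally, every $n>1$ with $b(n)\neq0$ has at least three prime factors, counted with multiplicity. Hence
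\begin{equation}
\label{primes}
a(p)=a(p^2)=0\qquad\text{for all primes }p>J.
\end{equation}

\medskip
{\it The argument on the critical line.} For $0<x<1$ we have $D(z)=U(z)+R(z)$, where
\begin{align*}
U(z)&=\int_{L_0}^\infty\int_{I_L}S(\tau)\,L\tilde\varphi\big(L(z-i\tau)\big)\dd\tau\,\frac{\dd L}L,\\
R(z)&=\int_{L_0}^\infty\int_{I_L}S(\tau)\,\Delta_L(z-i\tau)\dd\tau\,\frac{\dd L}L.
\end{align*}
The first integral converges absolutely by \eqref{decay}. By Lemma 1(b) the second converges absolutely and locally uniformly in the whole strip $|x|<1$. Thus $R(z)$ is holomorphic there, and $R(0)\ll1$.

Let $0<\delta<1$. To estimate $R'(it)$ we apply Lemma 1(a) when $L<\delta\ell(t)$. When $L\geq\delta\ell(t)$ and $\tau\in I_L$ we have $|t-\tau|\leq2e^{L/\delta}$, so Lemma 1(c) applies. We obtain
\begin{equation}
\label{R}
|R'(it)|\leq C_3\delta\ell(t)+O_\delta(1),
\end{equation}
with $C_3$ independent of $\delta$.

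Turning to $U(z)$, we note that $L\tilde\varphi(Lw)=\int_0^\infty\varphi(y/L)e^{-yw}\dd y$ and
\[
\int_{Y(\tau)}^\infty\varphi(y/L)\frac{\dd L}L=1-\chi\big(y/Y(\tau)\big).
\]
Interchanging the integrations and taking real parts, we find
\[
\Re U(z)=\pi\,\Pi S(z)-\int_\RR S(\tau)\int_0^\infty\chi\big(y/Y(\tau)\big)e^{-xy}\cos\big(y(t-\tau)\big)\dd y\dd\tau,
\]
where
\[
\Pi S(z)=\frac1\pi\int_\RR\frac{x\,S(\tau)}{x^2+(t-\tau)^2}\dd\tau
\]
is the Poisson integral of $S$. Uniformly for $0\leq x\leq1$, the integral over $y$ is $O(Y(\tau))$, and two partial integrations show that it is also $O(|t-\tau|^{-2})$. So the double integral is continuous up to $x=0$, where it equals $\pi KS(t)$.

Now put
\[
\Xi(z)=\omega^{-1/2}\gamma(1/2+z)F(1/2+z)\qquad(x>0)
\]
and
\begin{equation}
\label{map}
g^*=KS,\qquad h^*(t)=\frac1\pi\Big(\Im P(1/2+it)+\Re R(it)+\Im E(it)\Big).
\end{equation}
In view of \eqref{F}, we have shown that a branch of the argument satisfies
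\begin{equation}
\label{arg}
\arg\Xi(z)=\pi\,\Pi S(z)+H(z),\qquad H(it)=\theta(t)-\pi g^*(t)+\pi h^*(t),
\end{equation}
with $H(z)$ continuous for $0\leq x<1$.

\medskip
{\it The fixed point.} We claim that, for suitable constants, $(g,h)\mapsto(g^*,h^*)$ maps $\KK$ into itself. First, $|h^*(0)|\leq|P(1/2)|+O(1)$, and we take this bound as $C_1$. Next we choose $\delta$ with $C_3\delta\leq\eps^2$, and $k_0$ so large that the left hand side of \eqref{E} is at most $\eps^2\ell(0)$ in absolute value. Then \eqref{R} gives
\[
\pi|(h^*)'(t)|\leq2\eps^2\ell(t)+\sup_{v\in\RR}|P'(1/2+iv)|+O_\delta(1)\leq\pi\eps^2\ell(t)
\]
for all $t$, provided $Q$ is large.

It remains to show that $|(KS)'|\leq\eps\ell$ on $\RR$ for all pairs in $\KK$ and all $\omega$, once $Q$ is large. Otherwise there would be counterexamples along a sequence $Q_\nu\to\infty$, at points $\tau_\nu$. Then $\ell_\nu\to\infty$, and Lemma 2 with $\eps_1=\eps$ and $\eps_2=\eps^2$ would give $\eps\leq2C_0\eps^2$, contrary to the choice of $\eps$. This proves the claim and determines $Q_0$.

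The map is also continuous. Indeed, suppose that $(g_\nu,h_\nu)\to(g,h)$ in $\KK$. The corresponding functions $S_\nu$ converge to $S$ outside the discrete set $N^{-1}(\ZZ+1/2)$. By dominated convergence $g_\nu^*\to g^*$ and $h_\nu^*\to h^*$ pointwise, hence locally uniformly by the bounds on their derivatives.

By the Schauder-Tychonoff theorem, a continuous self-map of a non-empty compact convex subset of a locally convex Hausdorff space has a fixed point. From now on we assume that
\[
g^*=g,\qquad h^*=h.
\]

\medskip
{\it The functional equation and the zeros.} Now \eqref{arg} gives $H(it)=\pi N(t)$. Suppose first that $N(t_0)\notin\ZZ+1/2$. Then $S$ is continuous near $t_0$, so $\arg\Xi(z)$ extends continuously to the imaginary axis near $it_0$, with the constant value
\[
\pi\big(S(t)+N(t)\big)=\pi\lfloor N(t_0)+1/2\rfloor\in\pi\ZZ.
\]
By the reflection principle for harmonic functions, $\log\Xi(z)$ continues holomorphically to a neighbourhood of $it_0$. There $\Xi(z)$ is non-zero, and real on the axis.

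Suppose next that $N(t_0)\in\ZZ+1/2$. The function $\arg(z-it_0)$ is $\pi$ times the Poisson integral of $\frac12\operatorname{sgn}(t-t_0)$, and $S(t)-\frac12\operatorname{sgn}(t-t_0)$ extends continuously to $t_0$. Hence the argument of $\Xi(z)/(z-it_0)$ extends continuously to the axis near $it_0$, with the constant value $\pi N(t_0)$. Reflecting again, we see that $\Xi(z)$ continues holomorphically across $it_0$ and has a simple zero there.

Thus $\Xi(z)$ is holomorphic for $x\geq0$ and real for $x=0$. It therefore extends to an entire function with $\Xi(z)=\overline{\Xi(-\overline z)}$. Its zeros are simple, and they are exactly the points $it$ with
\begin{equation}
\label{zeros}
N(t)\in\ZZ+1/2.
\end{equation}
Hence $\Lambda(s)=\omega^{1/2}\Xi(s-1/2)$ satisfies \eqref{FE} and (ii), and $F(s)=\Lambda(s)/\gamma(s)$ is entire.

By \eqref{logF}, Stirling's formula and the symmetry of $\Xi$, for $x\neq0$ we have
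\[
\log|\Xi(z)|\leq C(1+|z|)\log(2+|z|)+C\log(2+1/|x|),
\]
where $C$ may depend on $Q$ and $P$. The last term has bounded averages over discs of radius $1$. Since $\log|\Xi|$ is subharmonic, $\Xi(z)$ has order at most $1$, and the same then holds for $F(s)$. Therefore $F\in\SS^\sharp$.

\medskip
{\it Absence of an Euler product.} Suppose that \eqref{PEP} holds. We may enlarge $\PP$ so that it contains all primes $p\leq J$. By \eqref{primes}, $a(n)=0$ unless every prime $p\notin\PP$ dividing $n$ satisfies $p^3\mid n$. Since the $a(n)$ are bounded, the Dirichlet series of $F(s)$ converges absolutely for $\si>1/3$, so $F(2/5+it)$ is bounded. On the other hand, \eqref{FE}, Stirling's formula and \eqref{logF} give
\[
|F(2/5+it)|\asymp_F|t|^{d/10}|F(3/5+it)|\asymp_F|t|^{d/10}\qquad(|t|\to\infty).
\]
This contradiction proves (iii), and the proof of Theorem 1 is complete.

\section{Proof of Theorem 2}

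Let $F(s)$ be the function constructed in Section 4. The boundedness of $F(s)$ and $1/F(s)$ for $\si\geq1/2+\delta$ follows at once from \eqref{F} and \eqref{logF}.

To study the zeros we keep $Q$ fixed and let $t\to+\infty$. Since $h=h^*$ and \eqref{R} holds for every $0<\delta<1$, from \eqref{E} and \eqref{map} we get $h'(t)=o(\ell(t))$. Put
\[
\eps_1=\limsup_{t\to+\infty}\frac{|g'(t)|}{\ell(t)}\leq\eps,
\]
and choose $\tau_\nu\to+\infty$ along which this upper limit is attained. As $g=KS$, we may apply Lemma 2 with $g_\nu=g$, $h_\nu=h$ and $\eps_2=0$. It gives
\[
\eps_1\leq C_0\eps_1^2\leq\eps_1/2,
\]
hence $\eps_1=0$. By \eqref{theta} we conclude that
\[
N'(t)\sim\frac d{2\pi}\log t\qquad(t\to+\infty).
\]
According to \eqref{zeros}, consecutive ordinates satisfy $N(t_{k+1})-N(t_k)=1$. The asymptotic formula for $t_{k+1}-t_k$ follows, and Theorem 2 is proved.

\begin{thebibliography}{99}

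\bibitem{BT} A.R.Booker, F.Thorne - {\sl Zeros of $L$-functions outside the critical strip} - Algebra Number Theory {\bf 8} (2014), 2027--2042.

\bibitem{CG} J.B.Conrey, A.Ghosh - {\sl Tur\'an inequalities and zeros of Dirichlet series associated with certain cusp forms} - Trans. Amer. Math. Soc. {\bf 342} (1994), 407--419.

\bibitem{DH} H.Davenport, H.Heilbronn - {\sl On the zeros of certain Dirichlet series I, II} - J. London Math. Soc. {\bf 11} (1936), 181--185 and 307--312.

\bibitem{DMV} H.G.Diamond, H.L.Montgomery, U.M.A.Vorhauer - {\sl Beurling primes with large oscillation} - Math. Ann. {\bf 334} (2006), 1--36.

\bibitem{Fur} R.Furmaniak - {\sl An explicit entire function of order one with all zeros on a line and bounded in a half-plane} - arXiv:2601.18687.

\bibitem{Gon} S.M.Gonek - {\sl Finite Euler products and the Riemann hypothesis} - Trans. Amer. Math. Soc. {\bf 364} (2012), 2157--2191.

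\bibitem{GHK} S.M.Gonek, C.P.Hughes, J.P.Keating - {\sl A hybrid Euler-Hadamard product for the Riemann zeta function} - Duke Math. J. {\bf 136} (2007), 507--549.

\bibitem{IK} H.Iwaniec, E.Kowalski - {\sl Analytic Number Theory} - Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{KK} J.Kaczorowski, M.Kulas - {\sl On the non-trivial zeros off the critical line for $L$-functions from the extended Selberg class} - Monatsh. Math. {\bf 150} (2007), 217--232.

\bibitem{KP1} J.Kaczorowski, A.Perelli - {\sl On the structure of the Selberg class, I: $0\leq d\leq1$} - Acta Math. {\bf 182} (1999), 207--241.

\bibitem{KP7} J.Kaczorowski, A.Perelli - {\sl On the structure of the Selberg class, VII: $1<d<2$} - Ann. of Math. {\bf 173} (2011), 1397--1441.

\bibitem{LS} J.C.Lagarias, M.Suzuki - {\sl The Riemann hypothesis for certain integrals of Eisenstein series} - J. Number Theory {\bf 118} (2006), 98--122.

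\bibitem{MV} H.L.Montgomery, R.C.Vaughan - {\sl Hilbert's inequality} - J. London Math. Soc. (2) {\bf 8} (1974), 73--82.

\bibitem{Rig} M.Righetti - {\sl Zeros of combinations of Euler products for $\si>1$} - Monatsh. Math. {\bf 180} (2016), 337--356.

\bibitem{SW} E.Saias, A.Weingartner - {\sl Zeros of Dirichlet series with periodic coefficients} - Acta Arith. {\bf 140} (2009), 335--344.

\bibitem{Sei} K.Seip - {\sl Universality and distribution of zeros and poles of some zeta functions} - J. Anal. Math. {\bf 141} (2020), 331--381.

\bibitem{Sel} A.Selberg - {\sl Old and new conjectures and results about a class of Dirichlet series} - In {\sl Proc. Amalfi Conf. Analytic Number Theory}, 367--385, Universit\`a di Salerno 1992.

\end{thebibliography}
\end{document}
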